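\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Infinite Crossed Products]{Infinite Reduced Crossed Products Satisfying the Coboundary Condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a countable group $G$ act on a zero-dimensional compact space $X$. If $C(X) \rtimes_r G$ is stably finite, then no non-zero, non-negative function in $C(X, \mathbb{Z})$ is a coboundary. The converse is known for $\mathbb{Z}$, for free groups, and for minimal actions. We show that it is false in general: there is a free action of a finitely presented group on the Cantor set which satisfies the coboundary condition and whose reduced crossed product contains a non-unitary isometry and a non-zero properly infinite projection. For the same group, a limit of subshifts with fully supported invariant measures can have an infinite crossed product, so no criterion in terms of approximate orbits is possible.
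\end{abstract}

\maketitle

\section{Introduction}\label{sec:Introduction}

An action of a countable group $G$ on a compact space $X$ determines a unital $C^*$-algebra, the reduced crossed product $C(X) \rtimes_r G$. A basic problem is to decide from the dynamics whether this algebra is \emph{finite}, meaning that its isometries are all unitary, or \emph{stably finite}, meaning that all of its matrix algebras are finite. An invariant probability measure of full support is enough, since it induces a faithful trace, but it is not necessary. For $G = \mathbb{Z}$, Pimsner proved in \cite{Pimsner} that finiteness and stable finiteness both hold precisely when every point lies on arbitrarily accurate periodic pseudo-orbits.

When $X$ is zero-dimensional, Pimsner's condition has a form which makes sense for every group. A \emph{coboundary} is a finite sum of functions $f - f \circ g$ with $f \in C(X, \mathbb{Z})$ and $g \in G$. The action satisfies the \emph{coboundary condition} if the only non-negative coboundary is $0$. Informally, no finite family of clopen sets can be cut up and moved onto a proper part of itself. Coboundaries vanish in $K_0(C(X) \rtimes_r G)$, which gives the first assertion of the following theorem. The theorem collects the earlier work closest to ours.

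\begin{theorem}\label{thm:Known}
Let a countable group $G$ act on a zero-dimensional compact metrizable space $X$. If $C(X) \rtimes_r G$ is stably finite, then the action satisfies the coboundary condition. The converse holds in each of the following cases:
\begin{enumerate}
  \item $G = \mathbb{Z}$ \textup{(\cite{Pimsner, Brown})};
  \item $G$ is a finitely generated free group \textup{(\cite{KerrNowak, RainoneMF})};
  \item the action is minimal \textup{(\cite{RainoneFinite, RainoneSchafhauser})}.
\end{enumerate}
\end{theorem}

Case (3) was extended to minimal ample groupoids by Rainone and Sims \cite{RainoneSims} and by B\"onicke and Li \cite{BonickeLi}. These results leave open whether the converse holds for all actions. In the minimal case the proof produces a faithful trace, which need not exist in general. For free groups it produces finite models of the action, and these need not respect the relations of any other group.

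We show that the converse is false. There is a finitely presented group $G$ and a free action of $G$ on the Cantor set which satisfies the coboundary condition, but whose reduced crossed product is not finite and even contains a non-zero properly infinite projection (Corollary \ref{cor:Cantor}). The failure cannot be repaired by asking for better approximate orbits. We find a subshift $X$ over $G$ with infinite crossed product which is a limit of subshifts carrying invariant probability measures of full support (Theorem \ref{thm:Main}). In particular, the algebraic crossed product of $X$ is a stably finite ring whose reduced completion is infinite. Such a limit cannot occur for an exact group (Theorem \ref{thm:Exact}).

The isometry comes from a weighted shift on directed trees in the sense of \cite{WeightedShifts}. Shifts of this kind were used in \cite{Schafhauser} to exhibit left-invertible, non-invertible elements of topological graph algebras. In that setting the loss of surjectivity can be seen in the underlying graph, and we need to hide it. We place an expander on each level of the trees and restrict the shift to the vectors which are constant on the levels. The projection onto these vectors belongs to the crossed product because of the spectral gap; it is a ghost projection like those of Higson, Lafforgue, and Skandalis \cite{HLS}. Cutting the trees off at a high level destroys the isometry, but no window of bounded size can detect that this has happened. Non-unitary isometries built from Kazhdan projections also appear in recent work on tensor products (see \cite{Moradi, Ozawa} and the references there). To fit the whole structure into a group, we follow Gromov's idea \cite{Gromov} of embedding expanders by small cancellation, using theorems of Osajda \cite{Osajda} and of Gruber and Sisto \cite{GruberSisto}.

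Section \ref{sec:Subshifts} sets up subshifts and their crossed products, and Section \ref{sec:SmallCancellation} records the two small cancellation theorems. In Section \ref{sec:Tower} we build a tower of expanders and a group containing it. The subshift is defined and approximated in Section \ref{sec:TheSubshift}, and the main results are proved in Section \ref{sec:Finiteness}.

All groups are countable and discrete, with identity $e$. Apart from the Cayley graphs in Section \ref{sec:SmallCancellation}, graphs have no loops or multiple edges, and they carry the path metric. A \emph{cycle} is a simple closed path of length at least $3$. The point mass at $g$ in $\ell^2(G)$ is written $\delta_g$.

\section{Subshifts and Crossed Products}\label{sec:Subshifts}

Let $2^G$ be the compact space of all subsets of $G$, with $G$ acting by left translation. A \emph{subshift} is a non-empty, closed, invariant set $X \subseteq 2^G$. Given a finite set $K \subseteq G$, the \emph{$K$-patterns} of $x \in 2^G$ are the sets $g^{-1}x \cap K$ with $g \in G$. We write
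\[ L_K(X) = \{ x \cap K : x \in X \} \]
for the set of all $K$-patterns of points of $X$. Subshifts $Y_n$ \emph{converge} to $X$ if, for each finite $K$, we have $L_K(Y_n) = L_K(X)$ for all large $n$. This is convergence in the Hausdorff metric.

\begin{definition}
A subshift is \emph{approximable} if it is a limit of subshifts each of which has an invariant Borel probability measure of full support.
\end{definition}

Let $u_g \in C(X) \rtimes_r G$ be the canonical unitaries, so that $u_g f u_g^* = f \circ g^{-1}$, and let $\mathbb{E}$ be the canonical faithful expectation onto $C(X)$. The \emph{algebraic crossed product} $\mathcal{A}(X)$ is the dense $*$-subalgebra of finite sums $\sum_g f_g u_g$ with each $f_g$ locally constant. A ring is \emph{stably finite} if $ba = 1$ implies $ab = 1$ for square matrices over it. For $C^*$-algebras this agrees with the earlier definition.

\begin{lemma}\label{lem:Approximable}
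Let $X$ be an approximable subshift.
\begin{enumerate}
  \item If $f_1, \ldots, f_m : X \rightarrow \mathbb{R}$ are locally constant, $g_1, \ldots, g_m \in G$, and the function $f = \sum_i (f_i - f_i \circ g_i)$ is non-negative, then $f = 0$. In particular, $X$ satisfies the coboundary condition.
  \item The ring $\mathcal{A}(X)$ is stably finite.
\end{enumerate}
\end{lemma}

\begin{proof}
A locally constant function on $X$ extends to a locally constant function on $2^G$, and the extension depends only on $x \cap K$ for some finite $K$.

For (1), extend the $f_i$, and extend $f$ by the same formula. Choose $K$ so that $f(x)$ depends only on $x \cap K$, and choose a subshift $Y$ with $L_K(Y) = L_K(X)$ which has an invariant probability measure $\mu$ of full support. Then $f$ takes the same values on $Y$ as on $X$. Since $f \geq 0$ on $Y$ and $\int f \, d\mu = 0$, these values are all zero.

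For (2), suppose $a, b \in M_n(\mathcal{A}(X))$ and $ba = 1$. Lift $a$ and $b$ to $M_n(\mathcal{A}(2^G))$. Choose $K$ so that all coefficient functions of $ba - 1$ and $ab - 1$ depend only on $x \cap K$, and choose $Y$ and $\mu$ as before. Then $ba = 1$ over $Y$. The trace $\mu \circ \mathbb{E}$ on $C(Y) \rtimes_r G$ is faithful, so $ab = 1$ over $Y$, and hence also over $X$.
\end{proof}

For exact groups the second conclusion passes to the completion. The argument is standard and is included for comparison with our example.

\begin{theorem}\label{thm:Exact}
Suppose $G$ is exact and the subshifts $Y_n$ converge to $X$. If each $B_n = C(Y_n) \rtimes_r G$ is stably finite, then so is $C(X) \rtimes_r G$.
\end{theorem}

\begin{proof}
The set $U = \bigcup_n Y_n \times \{n\}$ is open and dense in its closure $T = U \cup (X \times \{\infty\})$ in $2^G \times (\mathbb{N} \cup \{\infty\})$. Restriction therefore gives an injective $*$-homomorphism $C(T) \rtimes_r G \rightarrow \prod_n B_n$, and it maps $C_0(U) \rtimes_r G$ onto $\bigoplus_n B_n$. By exactness, the quotient by this ideal is $C(X) \rtimes_r G$. Thus $C(X) \rtimes_r G$ embeds unitally in the stably finite algebra $\prod_n B_n / \bigoplus_n B_n$.
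\end{proof}

We will compute in the regular representations. For $x \in X$, define the representation $\pi_x$ of $C(X) \rtimes_r G$ on $\ell^2(G)$ by
\[ \pi_x(f) \delta_g = f(g^{-1}x) \delta_g \qquad \text{and} \qquad \pi_x(u_s) \delta_g = \delta_{gs^{-1}}. \]
Then $\langle \pi_x(a) \delta_g, \delta_g \rangle = \mathbb{E}(a)(g^{-1}x)$. As $\mathbb{E}$ is faithful, we obtain the following.

\begin{lemma}\label{lem:Faithful}
If $\mathcal{F} \subseteq X$ and the translates of the points of $\mathcal{F}$ are dense in $X$, then $\bigoplus_{x \in \mathcal{F}} \pi_x$ is faithful.
\end{lemma}

Let $\chi \in C(X)$ be the indicator function of $\{ x \in X : e \in x \}$, so that $\pi_x(\chi)$ is the projection onto $\ell^2(x) \subseteq \ell^2(G)$. For a finite set $S \subseteq G$, put $m_S = \sum_{s \in S} \chi u_s^* \chi$. The operator $\pi_x(m_S)$ vanishes on $\ell^2(G \setminus x)$, and
\begin{equation}\label{eq:Shift}
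\pi_x(m_S) \delta_g = \sum_{h \in x \cap gS} \delta_h \qquad \text{for } g \in x.
\end{equation}

\begin{example}\label{ex:HalfLine}
Let $G = \mathbb{Z}$ and let $X$ be the orbit closure of $x = \{0, 1, 2, \ldots\}$. Then $\pi_x(m_{\{1\}})$ is the unilateral shift on $\ell^2(x)$, and $m_{\{1\}} + 1 - \chi$ is a non-unitary isometry. This subshift is not approximable. A truncation $\{0, \ldots, n\}$ of $x$ has a right endpoint, which is a pattern not occurring in $X$, and the indicator function of $\{ y \in X : 0 \in y,\ -1 \notin y \}$ is a coboundary.
\end{example}

\section{Graphical Small Cancellation}\label{sec:SmallCancellation}

Let $\Sigma$ be a finite set with a fixed-point-free involution $s \mapsto s^{-1}$. A \emph{labeling} of a graph $\Gamma$ assigns an element of $\Sigma$ to every oriented edge so that reversing the edge inverts the label. The label of a path is the word read along it. The labeling is \emph{reduced} if distinct edges leaving the same vertex have distinct labels. In that case a path is determined by its label and its initial vertex.

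The group $G(\Gamma)$ is generated by $\Sigma$, with $s^{-1}$ inverse to $s$, subject to the relations that the label of each closed path is trivial. If $\Gamma$ is connected, then each choice of base vertex gives a label-preserving map from $\Gamma$ to the Cayley graph of $G(\Gamma)$ which takes the base vertex to $e$.

A \emph{piece} is a path which has the same label as some other path. (Usually one disregards pairs of paths related by an automorphism of the labeled graph. Our convention only makes the following hypothesis stronger.) The graph in the next theorem may be infinite.

\begin{theorem}[Lemma 2.15 in \cite{GruberSisto}]\label{thm:GruberSisto}
Let $\Gamma$ be a connected graph with a reduced labeling. Suppose that whenever a piece $q$ is a subpath of a cycle $\gamma$, we have $|q| < |\gamma|/6$. Then every label-preserving map from $\Gamma$ to the Cayley graph of $G(\Gamma)$ is an isometric embedding.
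\end{theorem}

\begin{theorem}[Theorem 2.7 and Remark 2.8 in \cite{Osajda}]\label{thm:Osajda}
Let $0 < \lambda \leq 1/6$, and let $(W_n)$ be a sequence of finite connected graphs of uniformly bounded degree with girths $g_n$. Suppose that $\sup_n \operatorname{diam}(W_n)/g_n < \infty$ and that $1 < \lfloor \lambda g_n \rfloor < \lfloor \lambda g_{n+1} \rfloor$ for all $n$. Then $\coprod_n W_n$ has a reduced labeling by a finite set such that no non-backtracking path in $W_n$ of length at least $\lambda g_n$ is a piece of $\coprod_n W_n$. If the sequence $(W_n)$ is computable, the labeling may be taken to be computable.
\end{theorem}

\section{A Tower of Expanders}\label{sec:Tower}

Theorem \ref{thm:Osajda} concerns a sequence of disjoint finite graphs. We need a single connected graph in which expanders of all scales are joined to their neighbors. Such a graph necessarily has short cycles, so we arrange for them to occur only near the bottom.

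For $k \geq 0$, let $\Lambda_k$ be the Cayley graph of $\mathrm{SL}_2(\mathbb{Z}/3^{k+1}\mathbb{Z})$ with respect to
\[ \begin{pmatrix} 1 & 2 \\ 0 & 1 \end{pmatrix}^{\pm 1} \qquad \text{and} \qquad \begin{pmatrix} 1 & 0 \\ 2 & 1 \end{pmatrix}^{\pm 1}. \]
It is a connected $4$-regular graph with $24 \cdot 27^k$ vertices. We use the same symbol for a graph and for its vertex set. Let $A_k$ be the adjacency operator on $\ell^2(\Lambda_k)$, and let $P_k$ be the projection onto the constant functions. The next lemma is well known; the lower bound on the girth is due to Margulis \cite{Margulis}.

\begin{lemma}\label{lem:Expanders}
There are constants $0 < \eta \leq 1$ and $C > 0$ such that for all $k$,
\[ A_k \leq (4 - \eta) 1 + \eta P_k, \qquad \operatorname{diam}(\Lambda_k) \leq C(k+1), \qquad k < \operatorname{girth}(\Lambda_k) \leq 6k + 6. \]
\end{lemma}

\begin{proof}
The two matrices freely generate a subgroup of finite index in $\mathrm{SL}_2(\mathbb{Z})$. The uniform spectral gap follows from Selberg's theorem (see \cite[Chapter 4]{Lubotzky}), and it implies that the diameter is at most logarithmic in the number of vertices.

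A cycle of length $\ell$ gives a non-trivial reduced word of length $\ell$ whose value in $\mathrm{SL}_2(\mathbb{Z})$ is congruent, but not equal, to the identity modulo $3^{k+1}$. This matrix has norm at most $3^\ell$ and has an entry of modulus at least $3^{k+1} - 1$. Hence $\ell > k$. If the girth exceeded $2r$, where $r = 3k + 3$, then a ball of radius $r$ would contain at least $3^r > 24 \cdot 27^k$ vertices, which is impossible.
\end{proof}

Suppose that we are given maps $\sigma_k : \Lambda_{k+1} \rightarrow \Lambda_k$ whose fibers all have exactly $27$ elements. They need not preserve adjacency. Form a graph $\Theta$ from $\coprod_k \Lambda_k$ by adding a \emph{vertical} edge between $v$ and $\sigma_k(v)$ for each $k$ and each $v \in \Lambda_{k+1}$. The edges of the $\Lambda_k$ are called \emph{horizontal}, and the vertices of $\Lambda_k$ are said to have \emph{level} $k$. The graph $\Theta$ is connected and has degree at most $32$. Its vertical edges, directed upward, form a disjoint union of directed trees. We choose the $\sigma_k$ by a switching argument of the kind introduced by Erd\H{o}s and Sachs \cite{ErdosSachs}.

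\begin{lemma}\label{lem:Tower}
The maps $\sigma_k$ can be chosen computably so that every cycle in $\Theta$ through a vertex of level $k$ has length at least $k/2$.
\end{lemma}

\begin{proof}
It suffices to arrange that each cycle whose highest level is $k + 1$ has length at least $(k+1)/2$. Suppose $\sigma_0, \ldots, \sigma_{k-1}$ have been chosen. For a $27$-to-one map $\sigma : \Lambda_{k+1} \rightarrow \Lambda_k$, let $\Gamma_\sigma$ be the resulting graph on the levels $0, \ldots, k+1$. Call a cycle of $\Gamma_\sigma$ \emph{new} if it uses a vertical edge between the two top levels. New cycles exist, because $\Lambda_{k+1}$ is connected and $\sigma$ is not injective. The other cycles which meet level $k+1$ lie in $\Lambda_{k+1}$ and are long enough by Lemma \ref{lem:Expanders}.

Choose $\sigma$ so that the least length $m$ of a new cycle is as large as possible and, subject to this, the number of new cycles of length $m$ is as small as possible. Suppose for a contradiction that $m < (k+1)/2$, so $m \leq k/2$. Let $\{v, \sigma(v)\}$, with $v \in \Lambda_{k+1}$, be an edge of a new cycle of length $m$. The ball of radius $m + 1$ about $v$ has at most
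\[ 2 \cdot 32^{m+1} \leq 64 \cdot 6^k < |\Lambda_{k+1}| \]
vertices. Hence there is a $v' \in \Lambda_{k+1}$ at distance at least $m + 2$ from $v$, and in particular $\sigma(v') \neq \sigma(v)$. Let $\tau$ be obtained from $\sigma$ by exchanging the values at $v$ and $v'$. Then $\Gamma_\tau$ is obtained by deleting $\{v, \sigma(v)\}$ and $\{v', \sigma(v')\}$ and inserting $\{v, \sigma(v')\}$ and $\{v', \sigma(v)\}$.

The endpoints of each inserted edge are at distance at least $m + 1$ in $\Gamma_\sigma$. So a cycle using exactly one inserted edge is longer than $m$. Now consider a cycle using both. Removing them leaves two paths in $\Gamma_\sigma$ which avoid the deleted edges. If one of these paths joins $v$ to $v'$, the cycle is again longer than $m$. Otherwise one joins $v$ to $\sigma(v)$ and the other joins $v'$ to $\sigma(v')$. Each then forms a new cycle of $\Gamma_\sigma$ together with a deleted edge, so the cycle under consideration has length at least $2m$.

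Consequently, every new cycle of $\Gamma_\tau$ of length at most $m$ is a new cycle of $\Gamma_\sigma$ which avoids $\{v, \sigma(v)\}$. This contradicts the choice of $\sigma$. Thus a suitable $\sigma_k$ exists, and it can be found by a finite search.
\end{proof}

Fix $\Theta$ as in Lemma \ref{lem:Tower}. We label it by applying Theorem \ref{thm:Osajda} to overlapping bands of levels.

\begin{lemma}\label{lem:Labeling}
The graph $\Theta$ has a computable labeling which satisfies the hypotheses of Theorem \ref{thm:GruberSisto}, and in which the label of an oriented edge determines whether that edge is horizontal, upward, or downward.
\end{lemma}

\begin{proof}
For $n \geq 9$, let $W_n$ be the subgraph spanned by the levels $k$ with $2^n \leq k \leq 2^{n+3}$, and let $g_n$ be its girth. By Lemmas \ref{lem:Expanders} and \ref{lem:Tower},
\[ 2^{n-1} \leq g_n \leq 12 \cdot 2^n. \]
Any two vertices of $W_n$ can be joined by descending to level $2^n$, so $W_n$ is connected and $\operatorname{diam}(W_n) \leq 2^{n+4} + C(2^n + 1)$. Put $\lambda = 1/96$. Then $\lambda g_n \geq 2$ and $g_{n+6} \geq 2 g_n$. Hence for each $r \in \{0, \ldots, 5\}$, the graphs $W_n$ with $n \equiv r \pmod 6$ satisfy the hypotheses of Theorem \ref{thm:Osajda}. They are also pairwise vertex-disjoint in $\Theta$. Let $\ell_r$ be the labeling which the theorem provides, extended to the remaining edges of $\Theta$ by a blank symbol $*$.

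For an oriented edge $f$, let $t(f)$ be $\uparrow$ or $\downarrow$ if $f$ is vertical, according to its direction, and let $t(f)$ be the corresponding generating matrix if $f$ is horizontal. Let $\nu(f) = f$ if $f$ has an endpoint of level less than $2^{10}$, and let $\nu(f) = *$ otherwise. Define
\[ \ell(f) = \big(t(f), \nu(f), \ell_0(f), \ldots, \ell_5(f)\big). \]
The set $\Sigma$ of values of $\ell$ is finite. Inversion is defined coordinatewise, with $*$ fixed, and it has no fixed point on $\Sigma$ because of the first coordinate. Thus $\ell$ is a computable labeling.

Let $v$ be a vertex of level $k$. If $k \geq 2^{10}$, choose $n \geq 9$ with $2^{n+1} \leq k < 2^{n+2}$. Then every path of length at most $2^n$ starting at $v$ lies in $W_n$. In particular, the edges leaving $v$ are distinguished by $\ell_r$, where $r \equiv n \pmod 6$. If $k < 2^{10}$, they are distinguished by $\nu$. So $\ell$ is reduced.

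Now let $q$ be a piece of positive length which starts at $v$ and is a subpath of a cycle $\gamma$. Let $q' \neq q$ have the same label. Since $\ell$ is reduced, $q$ and $q'$ have different first edges. Looking at $\nu$, we see that $k \geq 2^{10}$; take $n$ and $r$ as above. Suppose $|q| \geq 2^{n-3}$, and let $q_0$ and $q_0'$ be the initial segments of $q$ and $q'$ of length $2^{n-3}$. Then $q_0$ is a non-backtracking path in $W_n$ of length at least $\lambda g_n$. No edge of $q_0'$ has a blank $\ell_r$-label, so $q_0'$ is a path in the disjoint union of the $W_j$ with $j \equiv r \pmod 6$. The choice of $\ell_r$ forces $q_0' = q_0$, a contradiction. Therefore, by Lemma \ref{lem:Tower},
\[ |q| < 2^{n-3} \leq k/16 < |\gamma|/6. \qedhere \]
\end{proof}

\begin{theorem}\label{thm:Group}
There are a finitely generated, recursively presented group $H$, a homomorphism $\varphi : H \rightarrow \mathbb{Z}$, finite sets $S_0 = S_0^{-1}$ and $S_1$ in $H$, and an identification of the vertices of $\Theta$ with a subset of $H$, such that for all vertices $v$ and $v'$,
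\begin{enumerate}
  \item $\varphi(v)$ is the level of $v$,
  \item $v' \in vS_0$ if and only if $v$ and $v'$ are joined by a horizontal edge, and
  \item $v' \in vS_1$ if and only if $v = \sigma_k(v')$ for some $k$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $H = G(\Theta)$ for the labeling of Lemma \ref{lem:Labeling}. The labels of closed paths can be enumerated, so $H$ is recursively presented. Choose a base vertex of level $0$, and use Theorem \ref{thm:GruberSisto} to regard $\Theta$ as an isometrically embedded subgraph of the Cayley graph of $H$. A closed path has equally many upward and downward edges. Hence there is a homomorphism $\varphi$ which takes the horizontal, upward, and downward labels to $0$, $1$, and $-1$, respectively, and it satisfies (1).

Let $S_0$ and $S_1$ be the sets of elements of $H$ represented by the horizontal labels and by the upward labels. The ``if'' parts of (2) and (3) are immediate. Every label occurs on an edge of $\Theta$, so it represents a non-trivial element of $H$. Thus if $v' \in vS_i$, then $v$ and $v'$ are at distance $1$ in $H$ and hence are adjacent in $\Theta$. Since $\varphi(v') = \varphi(v) + i$, the edge between them has the required type.
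\end{proof}

\section{The Subshift}\label{sec:TheSubshift}

Let $\mathbb{F}_2$ be the free group on $\alpha$ and $\beta$, and let $M \subseteq \mathbb{F}_2$ be the set of positive words, including the empty word $e$. In this section and the next, $G$ is any countable group containing $H \times \mathbb{F}_2$. For $w \in M$, define the \emph{cell}
\[ C_w = \Lambda_{|w|} \times \{w\} \subseteq H \times \mathbb{F}_2 \subseteq G, \]
and say that its points have level $|w|$. Set
\[ \Omega = \bigcup_{w \in M} C_w \qquad \text{and} \qquad \Omega_n = \bigcup_{|w| \leq n} C_w. \]
A finite set $x \subseteq \Omega$ is called \emph{thin} if $|x \cap C_w| \leq |C_w|/2$ for every $w \in M$.

\begin{definition}\label{def:Subshift}
Let $\mathcal{F}$ consist of $\Omega$ and all thin sets, including the empty set. Let $X \subseteq 2^G$ be the closure of $\{ gx : g \in G,\ x \in \mathcal{F} \}$.
\end{definition}

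In contrast with Example \ref{ex:HalfLine}, truncating $\Omega$ at a high level creates no new small patterns.

\begin{lemma}\label{lem:Truncation}
Let $K \subseteq G$ be finite and non-empty. For all sufficiently large $n$, every $K$-pattern of $\Omega_n$ belongs to $L_K(X)$.
\end{lemma}

\begin{proof}
Let $D$ be the maximum of $|\varphi(h)|$ over all $(h, w) \in K^{-1}K \cap (H \times \mathbb{F}_2)$. For any $g \in G$, the levels of two points of $gK \cap \Omega$ differ by at most $D$. Take $n \geq D$ with $24 \cdot 27^{n-D} \geq 2|K|$, and fix $g \in G$.

If $gK \cap \Omega \subseteq \Omega_n$, then $g^{-1}\Omega_n \cap K = g^{-1}\Omega \cap K$ belongs to $L_K(X)$. Otherwise, every point of $gK \cap \Omega$ has level greater than $n - D$. The set $y = gK \cap \Omega_n$ then has at most $|K|$ points and meets only cells with at least $2|K|$ points. So $y$ is thin, and $g^{-1}\Omega_n \cap K = g^{-1}y \cap K$ belongs to $L_K(X)$.
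\end{proof}

\begin{theorem}\label{thm:Approximable}
The subshift $X$ is approximable.
\end{theorem}

\begin{proof}
Since $G$ is countable, it suffices to find, for each non-empty finite $K \subseteq G$, a subshift $Y$ with $L_K(Y) = L_K(X)$ which has an invariant probability measure of full support.

Each element of $L_K(X)$ is a $K$-pattern of some $x \in \mathcal{F}$, and each $K$-pattern of $\Omega$ is a $K$-pattern of $\Omega_n$ for all large $n$. Applying Lemma \ref{lem:Truncation} and translating, we obtain finite sets $x_1, \ldots, x_m \subseteq G$ such that
\[ L_K(X) = \{ x_1 \cap K, \ldots, x_m \cap K \} \]
and every $K$-pattern of every $x_i$ belongs to $L_K(X)$.

We scatter copies of these sets at random. Put $E = K \cup x_1 \cup \cdots \cup x_m$ and $N = EK^{-1}KE^{-1}$. Give $\{0, 1, \ldots, m\}^G$ the product of the uniform measures. For a point $\omega$ of this space, call $g \in G$ \emph{active} if $\omega_g \neq 0$ and $\omega_{g'} = 0$ for all $g' \in gN \setminus \{g\}$. Define
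\[ y(\omega) = \bigcup_{g \text{ active}} g x_{\omega_g}. \]
The map $\omega \mapsto y(\omega)$ is continuous and equivariant. Let $\mu$ be the image of the product measure, and let $Y$ be the support of $\mu$.

If $gE$ and $g'E$ both meet $hK$, then $g' \in gN$. Hence $hK$ meets $gE$ for at most one active $g$. It follows that every $K$-pattern of $y(\omega)$ is either empty or a $K$-pattern of some $x_i$. As $\emptyset \in X$, we conclude that $L_K(Y) \subseteq L_K(X)$. Conversely, for each $i \geq 1$ there is positive probability that $e$ is active and $\omega_e = i$. In that event $y(\omega) \cap K = x_i \cap K$, because $E$ meets $K$. Thus $L_K(Y) = L_K(X)$.
\end{proof}

\section{Finiteness}\label{sec:Finiteness}

Recall that a projection $p$ is \emph{properly infinite} if there are $s_1$ and $s_2$ such that $s_1^*s_1 = s_2^*s_2 = p$, $s_1^*s_2 = 0$, and $s_1s_1^* + s_2s_2^* \leq p$.

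\begin{theorem}\label{thm:Infinite}
For the subshift $X$ of Definition \ref{def:Subshift}, the algebra $C(X) \rtimes_r G$ contains a non-zero properly infinite projection and a non-unitary isometry.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:Faithful}, $\bigoplus_{x \in \mathcal{F}} \pi_x$ is faithful. Define
\[ a = m_{S_0 \times \{e\}} \qquad \text{and} \qquad b_c = m_{S_1 \times \{c\}} \quad \text{for } c \in \{\alpha, \beta\}. \]
The element $a$ is self-adjoint. Identify $\ell^2(C_w)$ with $\ell^2(\Lambda_{|w|})$, and let $\xi_w = |C_w|^{-1/2} \sum_{g \in C_w} \delta_g$. By \eqref{eq:Shift} and Theorem \ref{thm:Group}(2), for each $x \in \mathcal{F}$ the operator $\pi_x(a)$ is the direct sum of a zero operator and the compressions of the $A_{|w|}$ to the subspaces $\ell^2(x \cap C_w)$.

Suppose that $x$ is thin. For $\zeta \in \ell^2(x \cap C_w)$, the Cauchy--Schwarz inequality gives $|\langle \zeta, \xi_w \rangle|^2 \leq \|\zeta\|^2/2$. By Lemma \ref{lem:Expanders},
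\[ \langle A_{|w|} \zeta, \zeta \rangle \leq (4 - \eta) \|\zeta\|^2 + \eta |\langle \zeta, \xi_w \rangle|^2 \leq (4 - \eta/2) \|\zeta\|^2. \]
Thus the spectrum of $\pi_x(a)$ lies in $[-4, 4 - \eta/2]$. The spectrum of $\pi_\Omega(a)$ lies in $[-4, 4 - \eta] \cup \{4\}$, and the vectors $\xi_w$ form an orthonormal basis of the eigenspace for $4$. Hence $4$ is an isolated point of the spectrum of $a$. Let $p \in C(X) \rtimes_r G$ be the corresponding spectral projection. Then $\pi_x(p) = 0$ for every thin $x$, and $\pi_\Omega(p)$ is the projection onto $\overline{\operatorname{span}} \{ \xi_w : w \in M \}$.

By \eqref{eq:Shift} and Theorem \ref{thm:Group}(3), for $(v, w) \in C_w$ we have
\[ \pi_\Omega(b_c) \delta_{(v, w)} = \sum_{\sigma_{|w|}(v') = v} \delta_{(v', wc)}. \]
Summing over $v$ and using $|C_{wc}| = 27 |C_w|$ gives $\pi_\Omega(b_c) \xi_w = \sqrt{27} \, \xi_{wc}$. Set $s_c = b_c p / \sqrt{27}$. Then $\pi_\Omega(s_c)$ takes $\xi_w$ to $\xi_{wc}$ and vanishes on the orthogonal complement of the $\xi_w$, while $\pi_x(s_c) = 0$ for thin $x$. The relations
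\[ s_\alpha^* s_\alpha = s_\beta^* s_\beta = p, \qquad s_\alpha^* s_\beta = 0, \qquad s_\alpha s_\alpha^* + s_\beta s_\beta^* \leq p \]
therefore hold in $\pi_x$ for every $x \in \mathcal{F}$, and so they hold in $C(X) \rtimes_r G$. Thus $p$ is non-zero and properly infinite. Finally, $z = s_\alpha + 1 - p$ satisfies $z^*z = 1$ and $1 - zz^* = p - s_\alpha s_\alpha^* \geq s_\beta s_\beta^* \neq 0$.
\end{proof}

\begin{theorem}\label{thm:Main}
There are a finitely presented group $G$ and a subshift $X \subseteq 2^G$ with the following properties:
\begin{enumerate}
  \item $X$ is a limit of subshifts whose reduced crossed products have faithful tracial states;
  \item $X$ satisfies the coboundary condition;
  \item the algebraic crossed product $\mathcal{A}(X)$ is stably finite;
  \item $C(X) \rtimes_r G$ is not finite and contains a non-zero properly infinite projection.
\end{enumerate}
\end{theorem}

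\begin{proof}
The group $H \times \mathbb{F}_2$ is finitely generated and recursively presented, so it embeds in a finitely presented group $G$ by Higman's theorem \cite{Higman}. Let $X$ be as in Definition \ref{def:Subshift}. Properties (1), (2), and (3) follow from Theorem \ref{thm:Approximable} and Lemma \ref{lem:Approximable}, and (4) is Theorem \ref{thm:Infinite}.
\end{proof}

The action on $X$ fixes the empty set, but isotropy plays no role in the example.

\begin{corollary}\label{cor:Cantor}
There is a free action of a finitely presented group on the Cantor set which satisfies the coboundary condition and whose reduced crossed product contains a non-unitary isometry and a non-zero properly infinite projection.
\end{corollary}

\begin{proof}
Let $G$ and $X$ be as in the preceding proof. Hjorth and Molberg \cite{HjorthMolberg} showed that every countably infinite group has a free action on the Cantor set with an invariant probability measure. Let $\rho$ be such a measure for $G$, and let $Z$ be its support. All orbits are infinite, so $\rho$ has no atoms and $Z$ has no isolated points. Hence $X \times Z$ is a Cantor set, and the diagonal action on it is free. Its reduced crossed product contains $C(X) \rtimes_r G$ as a unital subalgebra.

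Suppose $f = \sum_i (f_i - f_i \circ g_i) \geq 0$, where $f_i \in C(X \times Z, \mathbb{Z})$. Write $\bar{f}(x) = \int f(x, z) \, d\rho(z)$, and define $\bar{f}_i$ in the same way. These functions are locally constant, and $\bar{f} = \sum_i (\bar{f}_i - \bar{f}_i \circ g_i)$ by invariance of $\rho$. Lemma \ref{lem:Approximable}(1) gives $\bar{f} = 0$. Since $\rho$ has full support in $Z$, it follows that $f = 0$.
\end{proof}

\begin{remark}
The transformation groupoid in Corollary \ref{cor:Cantor} is ample, principal, and Hausdorff. So minimality cannot be removed from the characterization of stable finiteness by the coboundary condition in \cite{RainoneSims}, even for principal groupoids. Also, if a finitely generated free group acts on the same Cantor set through a surjection onto $G$, then the coboundaries are unchanged, and the new reduced crossed product is stably finite by Theorem \ref{thm:Known}(2). Finiteness is therefore not determined by the group of homeomorphisms which the action generates.
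\end{remark}

\begin{remark}
For subshifts over $\mathbb{Z}$, Pimsner's criterion imposes a separate requirement on each of the finite sets $L_K(X)$. Any criterion of this form defines a class of subshifts which is closed under limits. By parts (1) and (4) of Theorem \ref{thm:Main}, no such criterion characterizes finiteness or stable finiteness for our group $G$. Theorem \ref{thm:Exact} shows that a non-exact group is needed for this phenomenon. Our construction does not decide whether the coboundary condition implies stable finiteness for every exact group.
\end{remark}

\end{document}
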